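# Strongly Polynomial Minimum-Cost Flow in $nm^{1+o(1)}$ Time and Transportation in Almost-Quadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized strongly polynomial algorithm that finds a minimum-cost flow in an $n$-node, $m$-arc network with arbitrary real costs, capacities and demands in $nm^{1+o(1)}$ expected time. On uncapacitated networks, and in particular on the transportation problem, it takes $n^{2+o(1)}$ expected time. The best previous bounds, due to Orlin in 1988, were $\tilde O(m^2)$ for minimum-cost flow and $\tilde O(n^3)$ for transportation.

## 1 Introduction

In the minimum-cost flow problem, a commodity is produced at some nodes of a directed graph and consumed at others, and it must be shipped as cheaply as possible within the arc capacities. An algorithm is *strongly polynomial* if its number of arithmetic operations is polynomial in the size of the graph alone, and the numbers it produces have polynomial length.

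Borradaile, Klein, Mozes, Nussbaum and Wulff-Nilsen [1] showed that maximum flow with many sources and sinks in a planar graph takes $O(n\log^3 n)$ time, whatever the capacities. Almost-linear time has since been reached in all graphs, and with costs [2, 3], but those bounds grow with the bit-length of the data.

Bounds independent of the data have moved much more slowly. Tardos [4] gave the first for minimum-cost flow, and Galil and Tardos [5] obtained $O(n^2\log n\,(m+n\log n))$. Let $m_c$ be the number of nodes plus the number of arcs of finite capacity. In 1988 Orlin [6] obtained $O(m_c\log n\,(m+n\log n))$, which has remained the best bound.

Recent progress concerns problems in which only one kind of data is real. For real capacities and no costs, Dadush, Orlin, Sidford and Végh [7] obtained $\tilde O(n^{\omega-1}m_c)$ time, building on Orlin's $O(nm)$ algorithm [8]. For real costs and no capacities, Hair, Li, Li and Zhang [9] compute single-source shortest paths in almost-linear time. We treat the case in which all the data are real.

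**Our Result.** We improve Orlin's bound by a factor of almost $m/n$.

**Theorem 1.** *There is a strongly polynomial Las Vegas algorithm that solves the minimum-cost flow problem with real costs, capacities and demands in $O(m)+n\,m_c\,m^{o(1)}$ expected time.*

The bound is always at most $nm^{1+o(1)}$. It is a polynomial improvement whenever $m\ge n^{1+\Omega(1)}$. It gives no improvement when $m=O(n)$, and a subquadratic bound for that case remains open.

**Application to optimal transport.** The transportation problem, also called discrete optimal transport, is the uncapacitated problem on a complete bipartite graph. Here $m_c=n$.

**Corollary 2.** *The transportation problem on $n$ points with arbitrary real masses and costs can be solved exactly in $n^{2+o(1)}$ expected time.*

Since the cost matrix has to be read, the exponent is optimal.

**Application to node capacities and matching.** Splitting nodes turns node capacities into $n$ arc capacities. So the same $n^{2+o(1)}$ bound holds for node-capacitated minimum-cost flow and for maximum-weight bipartite $b$-matching. The bound of [7] for these problems without costs is $n^{\omega+o(1)}$.

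**Techniques.** The algorithm scales costs, using approximate optimality and arc fixing as in [4, 10]. The main new ingredient is a hierarchy of sparse networks that are correct only speculatively. A network with about $ng$ uncapacitated arcs is used at only about $n/g$ cost scales.

The hierarchy is built from random hitting sets [11]. Its analysis borrows the follow-the-perturbed-leader argument of Kalai and Vempala [12]. A single scale is handled by Orlin's contraction scheme [6] on top of a barrier method. That part uses the data structures of [13, 14], the idea from [13] of contracting arcs on which the barrier flow becomes large, and the isolation argument of [15].

### 1.1 Preliminaries

A network has costs $c$, capacities in $(0,\infty]$, and demands $b$. We write $\partial f$ for the vector of net inflows of $f$, and say that $f$ *routes* $\partial f$. A flow is *feasible* if it is nonnegative, respects the capacities, and routes $b$.

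Each arc has two *darts*: a forward one of cost $c(e)$, and a reverse one of cost $-c(e)$. A dart is *residual* if more flow can be sent along it. For a potential $y$ on the nodes, the *reduced cost* of a dart is
$$c_y(d)=c(d)+y(\mathrm{tail}(d))-y(\mathrm{head}(d)).$$
For potentials, $\|\cdot\|$ is the maximum norm.

We assume that the input has an optimal flow; Section 2 explains how to check this. We prepare the input as follows.

- Remove loops, and keep only the cheapest among parallel uncapacitated arcs.
- Add a root $r$ of demand zero, with an uncapacitated zero-cost arc to every node. These arcs cannot carry flow.
- Add an uncapacitated zero-cost loop at every node.

Call the result $G$, and call its uncapacitated arcs *plain*. We take $m\ge n$ to be a sufficiently large upper bound on its number of arcs. All potentials have $y(r)=0$.

A potential $y$ is *$\delta$-optimal* for a network $H$ if there is a feasible flow, called a *witness*, such that

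1. every residual dart has $c_y\ge-\delta$, and
2. every node is reachable from $r$ by residual darts with $c_y\le\delta$.

Let $\mathrm{err}_H(y)$ be the least such $\delta$. Clearly $\mathrm{err}_H(y)\le \mathrm{err}_H(y')+2\|y-y'\|$.

**Lemma 3** (proximity lemma). $\|y-y'\|\le n\,(\mathrm{err}_H(y)+\mathrm{err}_H(y'))$.

*Proof.* Let the errors be $\delta,\delta'$, with witnesses $f,f'$. By symmetry, suppose that $y'-y$ exceeds $n(\delta+\delta')$ somewhere. Then there is a nonempty node set $X\not\ni r$ such that every dart $d$ entering $X$ has $c_{y'}(d)<c_y(d)-\delta-\delta'$.

If $c_y(d)\le\delta$, then $f'$ saturates $d$. If $c_y(d)>\delta$, then $f$ saturates the reverse of $d$. In both cases $f'$ sends at least as much along $d$ as $f$ does. By condition 2, some dart of the first kind is residual for $f$. So $f'$ sends strictly more into $X$, although both flows route $b$. ∎

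Let $y^*$ be the distances from $r$ in the residual graph of an optimal flow of $G$. Then $\mathrm{err}_G(y^*)=0$, and any witness of this is an optimal flow. We call $s(e)=c_{y^*}(e)$ the *slack* of $e$. Plain arcs have nonnegative slack. Slacks appear only in the analysis.

### 1.2 Overview of the algorithm

Given a potential, one flow computation with small integer costs halves its error. To skip empty scales, we can choose a spanning tree of nearly tight arcs and make it exactly tight. The error then drops to about the largest slack in the tree. For a suitably random tree, only $\tilde O(n)$ tree arcs ever turn out to be slack. This already gives time $nm^{1+o(1)}$.

To go further, we must avoid reading most uncapacitated arcs at most scales. Sample $n/g$ *hubs*. If $u$ has many nearly tight outgoing arcs, one of them leads to a hub. Likewise, if $v$ has many nearly tight incoming arcs, one of them comes from a hub. We guess the potential differences between hubs, and enforce the guess by artificial arcs. The arc $uv$ is then implied by a path through the hubs and can be dropped. About $ng$ arcs remain, and we recurse on them.

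The guess eventually fails, and the recursive call cannot tell when. However, its answer is still accurate down to the scale of the failure, so the caller can measure the error and pass that scale itself. A guess about $n/g$ hubs fails only about $n/g$ times. Each level therefore spends about $(n/g)\cdot ng=n^2$ time on uncapacitated arcs.

## 2 The Algorithm

Let $K=2^{\lceil\sqrt{\log m}\rceil}$ and $L=\lceil\log_K n\rceil$. Let $N=2^Z$ be the least power of two above $m^{10}$.

**Hubs and anchors.** Let $R_0=V$. For $1\le i\le L$, obtain $R_i$ by keeping each node of $R_{i-1}$ independently with probability $1/K$.

For $i\ge1$, a level-$i$ *out-anchor* of $v$ is a plain arc from $v$ to $R_i$, and an *in-anchor* is a plain arc from $R_i$ to $v$. Let $a_i^+(H,v)$ and $a_i^-(H,v)$ be the least slack of such an arc in $H$, or $\infty$ if there is none. The finite numbers $a_i^\pm(G,v)$ are the *critical values*. There are at most $2nL$ of them, counted with multiplicity.

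The hubs are *good* if the following holds for all $i$ and $v$, and in both directions. If $v$ has at least $\lceil 5K^i\ln m\rceil$ plain arcs in that direction, then the $\lceil 5K^i\ln m\rceil$ of least slack include a level-$i$ anchor. Ties are broken in a fixed way. By a union bound, the hubs are good with probability $1-o(1)$.

**Links and pins.** For $i\ge 1$, a level-$i$ *link* is a triple $(p,e,q)$ of plain arcs, where $e=uv$, $p=uh$ is a level-$i$ out-anchor, and $q=h'v$ is a level-$i$ in-anchor. We regard the link as an undirected edge between $h$ and $h'$.

Its *pins* are a new uncapacitated arc $hh'$ of cost $c(e)-c(p)-c(q)$, and a new uncapacitated arc $h'h$ of the opposite cost. Their slacks are $\pm(s(e)-s(p)-s(q))$. Pins are not plain.

A level-0 link is any single arc. The slack of a link is the largest value of $|s|$ on its arcs.

Each network $H$ in the recursion has the nodes, demands, capacitated arcs and loops of $G$. It also has some of the other plain arcs, and at most $2nL$ pins. The following procedure is described in Section 3.

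> **Refine**$(H,y)$
> **Output:** a potential $y'$ with $\mathrm{err}_H(y')\le\mathrm{err}_H(y)$. If $\mathrm{err}_H(y)>4\,\mathrm{err}_H(y^*)$, then $\mathrm{err}_H(y')\le\mathrm{err}_H(y)/2$.
> **Running Time:** $|H|^{1+o(1)}$ expected. The same time suffices to compute $\mathrm{err}_H(y)$ and a witness.

The next one is described in Section 4.

> **Sparsify**$(j,H,y,F)$
> **Input:** a network, a potential, and a forest $F$ of level-$j$ links.
> **Output:** a network with $m_c+O(nK^j\log m)$ arcs that satisfies Lemma 5.
> **Running Time:** $\tilde O(|H|)$.

The main procedure receives, for each $i\le j$, a forest $F_i$ of level-$i$ links on the node set $R_i$. We call these links *inherited*. Their arcs need not belong to $H$.

> **Algorithm 1: Improve**$(j,H,y,F_0,\dots,F_j)$
>
> 1. Give each arc of $H$ an independent weight $w\in\{0,\dots,Z\}$, with $\Pr[w=0]=2^{-Z}$ and $\Pr[w=k]=2^{k-Z-1}$ for $k\ge1$. A link of $H$ weighs 1 plus the sum of the weights of its arcs. Inherited links are separate edges of weight 0.
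> 2. Repeat lines 3–8 $\lceil c_0K\log m\rceil$ times, for a large constant $c_0$. Then return $y$.
> 3. Execute $y:=\mathrm{Refine}(H,y)$ a total of $4Z$ times.
> 4. Let $\delta:=\mathrm{err}_H(y)$. If $\delta\in\{0,\infty\}$, return $y$.
> 5. Choose $\varepsilon'\in[N\delta,2N\delta]$ that differs by more than $4n\delta$ from $|c_y(e)|$, for every arc $e$ of $H$ or of an inherited link. An arc is *alive* if $|c_y(e)|\le\varepsilon'$. A link is alive if all its arcs are.
> 6. For $i\le j$, let $F_i'$ be a minimum-weight spanning forest of the alive level-$i$ links, both inherited and of $H$.
> 7. If $j=0$, let $y'$ be the potential with $c_{y'}=0$ on $F_0'$. Otherwise let $H':=\mathrm{Sparsify}(j,H,y,F_j')$ and $y':=\mathrm{Improve}(j-1,H',y,F_0',\dots,F_{j-1}')$.
> 8. If $\mathrm{err}_H(y')<\mathrm{err}_H(y)$, set $y:=y'$.

The number $\varepsilon'$ exists because fewer than $m^2$ arcs are involved. By condition 2 of $\delta$-optimality, $F_0'$ is a spanning tree.

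At the top level we sample the hubs and call $\mathrm{Improve}(L,G,0,F_0,\dots,F_L)$, where $F_i$ is any spanning forest of the level-$i$ links of $G$. If the result has error zero, we output its witness. Otherwise we start again.

**Correctness of Algorithm 1.** A network $H$ at level $j$ is *$\theta$-faithful* if

- **(F1)** $\mathrm{err}_H(y^*)\le\theta$, and
- **(F2)** $a_i^\pm(H,v)\le 2^{L-j}a_i^\pm(G,v)+\theta$ for all $v$ and $1\le i\le j$.

For forests $F=(F_0,\dots,F_j)$, define
$$\mathrm{load}(F;\theta,\varepsilon)=\sum_{i\le j}K^i\cdot\#\{\text{links of }F_i\text{ of slack}>\theta\}+\#\{\text{critical values in }(\theta,\varepsilon]\}.$$
A call is *$(\theta,\varepsilon)$-admissible* if

- $H$ is $\theta$-faithful and $\|y-y^*\|\le\varepsilon$;
- each $F_i$ connects the ends of every level-$i$ link of $H$ of slack at most $\varepsilon$; and
- $\mathrm{load}(F;\theta,\varepsilon)<K^{j+1}$.

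**Lemma 4.** *Fix good hubs. With probability at least $3/4$, a $(\theta,\varepsilon)$-admissible call returns $y$ with $\|y-y^*\|\le5n\theta$.*

The proof is in Appendix A. At the top level, $G$ is 0-faithful. The load is at most $\sum_iK^i|R_i|+2nL$, whose expectation is at most $3n(L+1)=o(K^{L+1})$. So the top call is $(0,\infty)$-admissible with probability $1-o(1)$, and each attempt finds $y^*$ with probability $3/4-o(1)$.

**Running Time Analysis.** We first show that line 6 needs only $O(|H|)$ links at each level $i\ge1$. Consider only alive plain arcs. Let $P_u$ be a lightest out-anchor of $u$, and let $Q_v$ be a lightest in-anchor of $v$. Let $e_u=uv'$ minimize $w(e_u)+w(Q_{v'})$, and let $e^v=u'v$ minimize $w(P_{u'})+w(e^v)$. The ends of any link $(p,e,q)$ with $e=uv$ are joined by the five links
$$(p,e_u,Q_{v'}),\quad(P_u,e_u,Q_{v'}),\quad(P_u,e,Q_v),\quad(P_{u'},e^v,Q_v),\quad(P_{u'},e^v,q).$$
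None of these is heavier than $(p,e,q)$, and there are $O(|H|)$ links of these forms.

Hence an iteration takes $|H|\,m^{o(1)}$ expected time, apart from its recursive call. A network at level $j$ has $O(m_cK^{j+1}\log m)$ arcs. This holds for $G$ too, because $K^L\ge n$. The number of iterations at level $j$ is at most $\lceil c_0K\log m\rceil^{L-j+1}$. The time spent at each level is therefore
$$m_c\,K^{L+2}\,O(\log m)^{L+2}\,m^{o(1)}=n\,m_c\,m^{o(1)}.$$

Potentials are formed from the costs by additions, subtractions and halvings, so they have polynomial length.

It remains to check that an optimal flow exists. Feasibility is tested by the procedure of Section 5 with zero costs. A feasible instance is unbounded exactly when its uncapacitated arcs contain a negative cycle. To test this, we run the algorithm on the circulation problem on those arcs with unit node capacities, which always has an optimum. This proves Theorem 1, given the procedures below.

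## 3 Measuring and Halving the Error of a Potential

We use the following procedure, described in Section 5.

> **SmallCostFlow**$(H)$
> **Input:** a network with real capacities and demands, and integer costs of magnitude $|H|^{O(1)}$.
> **Output:** a minimum-cost flow, or a report that $H$ is infeasible or has a negative cycle of uncapacitated arcs.
> **Running Time:** $|H|^{1+o(1)}$ expected.

To *fix* an arc $e$, we set its flow to zero if $c_y(e)>0$, and to its capacity if $c_y(e)<0$. We then remove it and adjust the demands.

If $\mathrm{err}_H(y)$ is finite, it is zero or one of the numbers $|c_y(e)|$. We find it by binary search. To test a value $\delta$, fix the arcs with $|c_y|>\delta$, failing if this requires infinite flow. Find a feasible flow on the other arcs, and check that all nodes are reachable from $r$ in its residual graph. The choice of flow does not matter, since adding a circulation does not change residual reachability.

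Now let $\delta=\mathrm{err}_H(y)$. If $\delta\in\{0,\infty\}$, Refine returns $y$. Otherwise it fixes the arcs with $|c_y|>3n\delta$, obtaining a network $H^\circ$ for which $y$ is still $\delta$-optimal. It calls SmallCostFlow on $H^\circ$ with the costs
$$\hat c(e)=\lceil4c_y(e)/\delta\rceil+1.$$
Each of these is found with $O(\log n)$ comparisons.

Suppose that some cycle of uncapacitated arcs is negative under $\hat c$. Its mean cost under $c$ is below $-\delta/4$. Hence $\mathrm{err}_H(y^*)>\delta/4$, and Refine may return $y$.

Otherwise, let $\hat y$ be the $\hat c$-distances from $r$ in the residual graph of the optimal flow, computed by [2, 3]. Refine returns $y'=y+\delta\hat y/4$. Since $|\delta\hat c/4-c_y|\le\delta/2$, this potential is $\delta/2$-optimal for $H^\circ$. By the proximity lemma, $\|y'-y\|\le3n\delta/2$. So the reduced costs of the fixed arcs keep their signs, and $y'$ is $\delta/2$-optimal for $H$.

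## 4 Eliminating Arcs That Are Implied by Paths Through Hubs

In this section, $\delta$, $\varepsilon'$ and "alive" refer to the calling iteration of Algorithm 1. The forest $F$ spans the alive level-$j$ links. Let $\pi$ be any assignment of values to $R_j$ under which the pins of $F$ have reduced cost zero.

> **Algorithm 2: Sparsify**$(j,H,y,F)$
>
> 1. Keep all loops and all arcs that are not plain. Add the pins of $F$.
> 2. For $1\le i<j$ and each node, keep a level-$i$ out-anchor and in-anchor of least $c_y$, if these exist.
> 3. For each $u$, keep an alive level-$j$ out-anchor $p(u)$ minimizing $c(p)-\pi(\mathrm{head}(p))$. For each $v$, keep an alive level-$j$ in-anchor $q(v)$ minimizing $c(q)+\pi(\mathrm{tail}(q))$. These may be undefined.
> 4. Call a plain arc *near* if $c_y\le8n\delta$. If $p(u)$ is undefined, keep the near arcs leaving $u$. If $q(v)$ is undefined, keep the near arcs entering $v$. In each case stop after $\lceil5K^j\ln m\rceil$ arcs.
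> 5. For a near arc $e=uv$ with $p(u)$ and $q(v)$ defined, its *bypass* is the walk formed by $p(u)$, a path of pins along $F$, and $q(v)$. Its *excess* is the cost of the bypass minus $c(e)$. Keep the $nK^j$ arcs of largest excess.
> 6. Return the network $H'$ of the arcs kept or added.

The bypass exists because $(p(u),e,q(v))$ is an alive link. Its cost can be read from $\pi$ in constant time. The bounds on size and time follow.

**Lemma 5.** *Suppose that the hubs are good, $H$ is $\theta$-faithful, and $\theta\le\min\{\delta,\beta\}$. Suppose also that every link of $F$ has slack at most $\beta$, and that fewer than $K^j$ critical values lie in $(\beta,\varepsilon']$. Then $H'$ is $N\beta$-faithful at level $j-1$.*

The proof is in Appendix B.

## 5 Routing Real Demands When the Costs Are Small Integers

This section implements SmallCostFlow. Its notation, and that of Appendices C and D, is independent of Sections 2–4. In particular, $m$ now bounds the size of the network at hand.

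We remove capacities by the standard transformation that adds a node for each capacitated arc [6]. We test for negative cycles using [2, 3], and discard loops. We then add a node $r$ with expensive arcs to and from every node. The instance is infeasible exactly when an optimal flow uses these arcs. Let $C=m^{O(1)}$ bound the magnitudes of all costs.

An *optimal potential* is an optimal solution of the dual linear program. An arc is *tight* if its reduced cost is zero.

**Lemma 6.** *In $m^{1+o(1)}$ time one can find a spanning forest $B$ such that each of its trees has total demand zero, and each of its arcs is tight under every optimal potential.*

To obtain a flow, we use isolation [15]. Multiply the costs by $4m^2$, and add to each an independent uniform integer from $\{1,\dots,2m\}$. An optimal flow for the new costs is optimal for the old ones.

If the new optimum is not unique, then some arc is empty in one optimal flow and used in another. With the other costs fixed, this happens for at most one cost of that arc. So the optimum is unique with probability at least $1/2$.

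In that case its support is a forest, which contains $B$ by strict complementarity. The optimum is then the unique flow on $B$ that routes $b$. We compute that flow. If it is nonnegative, it is optimal. Otherwise we try again.

### 5.1 Tools

Throughout, lengths lie between $m^{-O(1)}$ and $m^{O(1)}$. We use three deterministic results, with a common overhead $\gamma=m^{o(1)}$, $\gamma\ge\log m$.

**Integer flows** [3]. Minimum-cost flow with integer data of magnitude $m^{O(1)}$ takes time $\gamma$ per arc.

**Vertex sparsifiers** [14, Theorem 1.1]. Let an undirected graph and a set $A$ of terminals undergo insertions and deletions of edges and terminals. In time $\gamma$ per update, one can maintain a graph of size $\gamma(|A|+1)$ in which each distance between terminals is between 1 and $\gamma$ times its true value.

**Minimum-ratio cycles** [13], with flows stored in dynamic trees as in [2, Lemma 3.3]; see also [16]. Let a graph with lengths $\ell$ and gradients $g$ undergo edge insertions and deletions. The data structure stores a flow on each edge, which is zero at insertion. It supports the following in amortized time $\gamma$ per operation or update.

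- It finds an implicit circulation $\Delta$, and returns $g\cdot\Delta$ and a *length* $\ell(\Delta)\ge\sum_e\ell_e|\Delta_e|$. The ratio $g\cdot\Delta/\ell(\Delta)$ is at most $1/\gamma$ times the minimum of $g\cdot\Delta'/\sum_e\ell_e|\Delta'_e|$ over all nonzero circulations $\Delta'$.
- It adds a multiple of $\Delta$ to the stored flow, or reads the stored flow on an edge.
- For a fixed threshold $\xi$, it *reports* after each addition a set of edges that includes all those whose stored flow exceeds $\xi/\ell_e$ in magnitude. Provided that reported edges are reinserted, reporting takes amortized time $\gamma/\xi$ per unit of length added.

Together these tools route a demand vector $d$ with at most $k$ nonzero entries, as follows.

1. Make the support of $d$ the terminal set, and find a cheapest routing of $d$ in the sparsifier. For this, round lengths within a factor of two, and round $d$ to multiples of $\|d\|_1/m^{O(1)}$. The remainders can be sent to one terminal at negligible cost.
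2. Decompose the routing, using dynamic trees, into $O(\gamma k)$ shipments between pairs of terminals.
3. Keep a minimum-ratio structure whose gradients are zero. To ship from $u$ to $v$, temporarily insert an edge $vu$ of gradient $-1$ and the least allowed length, and add the appropriate multiple of the circulation found. The length used per unit shipped is at most $2\gamma\,\mathrm{dist}(u,v)$.

After replacing $\gamma$ by a fixed power of it, we have the following.

> **Routing.** In time $\gamma k$ we obtain a number $U$ that is at most $\gamma/2$ times the length of any flow routing $d$. For any $t>0$ we can then add, in time $\gamma k$, a flow of length at most $tU$ that routes $td$.

### 5.2 The Barrier

Fix an integral optimal potential with $y(r)=0$, and let $\sigma_e$ be the reduced cost of $e$ plus $m^{-6}$. Then $m^{-6}\le\sigma_e\le4C$. The algorithm maintains a strictly positive flow $x$. Define
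$$\Phi(x)=\sigma\cdot x-\sum_e\ln x_e,\qquad g(x)_e=\sigma_e-1/x_e,\qquad\|f\|_x=\sum_e|f_e|/x_e.$$
We use two elementary estimates:
$$\Phi(x)\ge\sigma\cdot x/2-O(m\log m),\tag{1}$$
$$\Phi(x+f)\le\Phi(x)+g(x)\cdot f+\sum_e(f_e/x_e)^2\quad\text{if }|f_e|\le x_e/2\text{ for all }e.\tag{2}$$
The algorithm does not know $\sigma$. On circulations, however, $\sigma$ acts as $c+m^{-6}$ does.

Let $h=\lceil\sqrt{\log m/\log\gamma}\,\rceil$ and $K=2\lceil m^{1/h}\rceil$. Let $\kappa=\gamma^{-c_1h}$ for a large constant $c_1$, and let $\eta=\kappa^3$. Both $K$ and $1/\eta$ are $m^{o(1)}$. We say that $x$ is *centered* if $|g(x)\cdot\Delta|\le\kappa\|\Delta\|_x$ for every circulation $\Delta$.

We store $x$ as an explicit vector $\hat x$ plus the flows in two minimum-ratio structures. One has gradients $c+m^{-6}-1/\hat x$, and the other is used for routing. All structures use lengths $1/\hat x_e$, and $\xi=\eta/20$. A reported arc is *refreshed*: we set $\hat x_e:=x_e$ and reinsert it everywhere. Thus $|x_e-\hat x_e|\le\eta\hat x_e/10$.

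The procedure Center repeatedly makes the first of the following *moves* that applies.

1. If the least entry $\hat x_e$ is below $1/(30C)$, send $\eta\hat x_e/4$ units around a directed cycle of at most three arcs through $e$ and $r$.
2. If the first structure finds a circulation of ratio at most $-\kappa/(2\gamma)$, scale it to a length in $[\eta/2,\eta]$ and add it.

When neither applies, $x$ is centered. Each move $\Delta$ has $\|\Delta\|_x\le2\eta$, and we call $2\eta$ its *charge*. A move of the first kind has $g(x)\cdot\Delta\le-\eta/8$. By (2), a move of either kind lowers $\Phi$ by at least $\kappa/(16\gamma)$ times its charge.

### 5.3 The Procedure

Demand is added to $x$ by the following procedure, described in Section 5.4.

> **Inject**$(d)$
> **Assumes:** $d$ has $k\ge2$ nonzero entries, and some flow $z\ge0$ with $\sigma\cdot z\le1$ routes $d$. The flow $z$ is not given.
> **Output:** $\partial x$ increases by $d$. The decrease $D$ of $\Phi$ satisfies $D\ge-k$.
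> **Running Time:** $(k+\max\{D,0\})\,m^{o(1)}$, amortized.

Let $\zeta=1/(12Cm)$. Each tree of $B$ has a representative node, and $r$ represents its own tree. Below, $T$ ranges over the trees that do not contain $r$.

> **Algorithm 3: TightForest**
>
> 1. Let $B$ be the forest with no arcs, and let $\mu:=\infty$. Form $x$ by sending, for each arc, $1/(Cm)$ units around a directed cycle of at most three arcs through that arc and $r$.
> 2. While some $b(T)\ne0$, perform a *phase* consisting of lines 3–5. Then return $B$.
> 3. Set $\mu:=\min\{\mu/2,\ \max_T|b(T)|/\zeta\}$.
> 4. Round each $b(T)/\mu$ toward zero to a multiple of $\zeta$, and subtract $\partial x(T)$. Place the result at the representative of $T$, and balance the sum at $r$. If the resulting vector $d$ is nonzero, call $\mathrm{Inject}(d)$.
> 5. While an arc $e$ with $\hat x_e\ge m^2$ joins two trees of $B$, add $e$ to $B$. Also add a reverse arc of cost $-c(e)$ to the network, and send one unit around the resulting 2-cycle.

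Appendix C shows that this algorithm proves Lemma 6.

### 5.4 Adding Demand Without Raising the Barrier

A short routing of $d$ may overload a few arcs, and we cannot afford to slow down all $k$ terminals for their sake. Instead we withhold the flow on the overloaded arcs. This leaves a demand with smaller support, which we route recursively.

Let $k_\ell=k/K^\ell$ and $\lambda_\ell=\eta k_{\ell+1}/5$. Let $t_0$ be the largest power of two below $1/(60Cm^7)$. Inject calls $\mathrm{Push}(0,td)$ for $t=t_0,t_0,2t_0,4t_0,\dots,1/2$.

> **Algorithm 4: Push**$(\ell,d')$
>
> Repeat the following *step* until the fractions $t$ sum to 1.
>
> 1. Call Center. Then compute the routing estimate $U$ for $d'$.
> 2. Let $t$ be the largest power of two with $tU\le\lambda_\ell/2$, or the remaining fraction if that is smaller.
> 3. Add a routing of $td'$ to the routing structure.
> 4. Call a reported arc *heavy* if its flow in that structure exceeds $\eta\hat x_e/4$ in magnitude. Remove that flow from each heavy arc, and let $d''$ be the demand routed by the removed flow. Refresh the reported arcs.
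> 5. If $d''\ne0$, call $\mathrm{Push}(\ell+1,d'')$.

Let $p$ be the net change to $x$ in lines 3–4, which we call the *push* of the step. Before line 3, each stored flow is at most $\eta\hat x_e/20$ in magnitude. So a heavy arc receives at least $\eta\hat x_e/5$ in line 3, and ends with $|p_e|\le\eta\hat x_e/20$. It follows that
$$|p_e|\le\eta x_e\ \text{ for all }e,\qquad\|p\|_x\le\lambda_\ell.\tag{3}$$
It also follows that there are at most $k_{\ell+1}/2$ heavy arcs. Hence a demand at depth $\ell$ has at most $k_\ell$ nonzero entries, and all depths are less than $h$.

An entry of $x$ can decrease only when all entries of $\hat x$ are at least $1/(30C)$, and then only by a fraction $2\eta$. So $x\ge1/(60Cm)$ at all times. The guarantees of Inject are proved in Appendix D.

The real demands enter only through lines 2–4 of Algorithm 3. The flows are rationals whose common denominator grows by $O(\log m)$ bits per operation. Lengths and gradients may be rounded to $O(\log m)$ bits without affecting the estimates. So all numbers have polynomial length.

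## Appendix A: Correctness of Algorithm 1

Fix a $(\theta,\varepsilon)$-admissible call at level $j$. We first bound how often its forests can lose a link.

Let $A_1$ be the set of arcs, of $H$ or of inherited links, that have $|s|\le\varepsilon$. List those with $|s|>\theta$ as $e_1,e_2,\dots$ in order of decreasing $|s|$, and put $A_{k+1}=A_k\setminus\{e_k\}$. This sequence does not depend on the weights drawn in line 1.

Fix $i\le j$, and consider the level-$i$ links whose arcs all lie in $A_k$. Let $\mu_{i,k}$ be the largest number of non-inherited links containing $e_k$ in any minimum spanning forest of these links. Let $b_i$ be the number of links of $F_i$ of slack greater than $\theta$.

**Lemma 7.** $\mathbb E\sum_k\mu_{i,k}\le2(3Z+2)\,b_i+m^3/N$.

*Proof.* Let $W_k$ be the minimum, over forests on $R_i$ made of links within $A_k$, of the weight plus $3Z+2$ times the number of trees. Every link weighs at most $3Z+1$, so minimum spanning forests attain $W_k$. Clearly $W_k\le W_{k+1}$.

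Fix all weights except the weight $w$ of $e_k$. Then $W_{k+1}$ does not depend on $w$. For $w\ge1$,
$$\mu_{i,k}(w)\le W_k(w)-W_k(w-1)\le W_{k+1}-W_k(w-1).$$
Since $\Pr[w]\le2\Pr[w-1]$ and $\Pr[0]=1/N$, we get
$$\mathbb E\,\mu_{i,k}\le2\,\mathbb E[W_{k+1}-W_k]+n/N.$$

Suppose $F_i$ has $t$ trees. It connects the ends of every link within $A_1$, so $W_1\ge(3Z+2)t$. Its links of slack at most $\theta$ show that the last $W_k$ is at most $(3Z+2)(t+b_i)$. Summing over $k$ proves the lemma. ∎

*Proof of Lemma 4.* We use induction on $j$. Let $\delta_t$, $\varepsilon_t$ and $F^t$ be the values computed in lines 4–6 of iteration $t$. Call the iteration *open* if $\delta_t>4\theta$.

The error is finite by (F1), and it never increases. So if some iteration is not open, the result has error at most $4\theta$, and the proximity lemma gives the claim. We bound the probability that all iterations are open.

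In an open iteration, line 3 has divided the error by at least $N^4$. In particular $\delta_1\le(\theta+2\varepsilon)/N^4$. Over the open iterations we therefore have
$$\varepsilon\ge\varepsilon_1>\varepsilon_2>\dots>\theta.$$
By the proximity lemma, $\|y-y^*\|\le2n\delta_t$, so $c_y$ is within $4n\delta_t$ of $s$. By the choice in line 5, an arc is then alive exactly when $|s|\le\varepsilon_t$.

Let $\beta_t$ be the least $\beta\ge\theta$ with $\mathrm{load}(F^t;\beta,\varepsilon_t)<K^j$. It exists because the load vanishes at $\beta=\varepsilon_t$. All links of $F_j^t$ have slack at most $\beta_t$.

Call the iteration *successful* if $\|y'-y^*\|\le5nN\beta_t$ in line 7. If $j=0$, this always holds, because $y'$ is tight on a spanning tree of arcs with $|s|\le\beta_t$.

If $j\ge1$, the recursive call is $(N\beta_t,\varepsilon_t)$-admissible, for the following reasons.

- Lemma 5 gives faithfulness, and $\|y-y^*\|\le2n\delta_t\le\varepsilon_t$.
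- For $i\ge1$, a level-$i$ link of $H'$ of slack at most $\varepsilon_t$ is an alive link of $H$. For $i=0$, the forest is a spanning tree.
- The load is below $K^j$ by the choice of $\beta_t$.

So, conditioned on the past, each open iteration is successful with probability at least $3/4$.

Suppose that iteration $t$ is successful and iteration $t+1$ is open. After line 8 the error is at most $\theta+10nN\beta_t\le N^2\beta_t$. Hence $0<\delta_{t+1}\le\beta_t/N^2$, and $\theta<\varepsilon_{t+1}<\beta_t$. By the minimality of $\beta_t$,
$$\mathrm{load}(F^t;\varepsilon_{t+1},\varepsilon_t)\ge K^j.\tag{4}$$

We now sum the left side of (4) over $t$. Each critical value in $(\theta,\varepsilon]$ is counted at most once, and so is each inherited link of slack above $\theta$.

Charge any other counted link of $F_i^t$ to the first of its arcs in the list, say $e_k$. Then $|s(e_k)|\in(\varepsilon_{t+1},\varepsilon_t]$, so $e_k$ is charged in only one iteration. When edges are deleted from a graph, the surviving edges of a minimum spanning forest extend to a new minimum spanning forest. So $e_k$ is charged at most $\mu_{i,k}$ times at level $i$. The sum is therefore at most
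$$\mathrm{load}(F;\theta,\varepsilon)+\sum_{i\le j}K^i\sum_k\mu_{i,k}.$$

By Lemma 7, this has expectation $O(K^{j+1}\log m)$. By Markov's inequality, with probability at least $7/8$, inequality (4) holds for only $O(K\log m)$ values of $t$.

On the other hand, by Azuma's inequality, the probability that all iterations are open and fewer than half are successful is at most $1/8$. For large $c_0$, it follows that all iterations are open with probability at most $1/4$. ∎

## Appendix B: Correctness of Algorithm 2

*Proof of Lemma 5.* By the proximity lemma, $\|y-y^*\|\le2n\delta$. So an arc is alive exactly when $|s|\le\varepsilon'$. Near arcs have $s\le12n\delta$, and the other plain arcs have $s>4n\delta>\theta$.

*Line 4 never stops early.* Suppose that $u$ has at least $\lceil5K^j\ln m\rceil$ near outgoing arcs. Since the hubs are good, $a_j^+(G,u)\le12n\delta$. By (F2), $a_j^+(H,u)\le N\delta\le\varepsilon'$, so $p(u)$ is defined. Incoming arcs are symmetric. Hence every dropped arc is either not near or has a bypass.

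*The chosen anchors are nearly the best.* Let $p_1,p_2$ be alive level-$j$ out-anchors of $u$. Their heads are joined by the alive link formed by $p_1$, $p_2$, and the loop at the head of $p_2$. So they lie in one tree of $F$.

Each new pin has $|s|\le3\beta$, so $\pi-y^*$ varies by at most $3n\beta$ on that tree. Therefore, whenever $p(u)$ is defined,
$$s(p(u))\le a_j^+(H,u)+3n\beta.$$
In that case also $a_j^+(G,u)\le\varepsilon'$. Unless this critical value lies in $(\beta,\varepsilon']$, (F2) gives
$$s(p(u))\le(2^L+1+3n)\beta\le5m\beta.$$
The same holds for $q(v)$.

*Dropped arcs have cheap bypasses.* The excess of $e=uv$ is within $3n\beta$ of $s(p(u))+s(q(v))-s(e)$. Each critical value in $(\beta,\varepsilon']$ concerns at most $n$ arcs. So fewer than $nK^j$ arcs have excess above $13m\beta$, and line 5 keeps them all. Every dropped near arc therefore satisfies
$$s(p(u))+s(q(v))\le s(e)+16m\beta.\tag{5}$$

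*Proof of (F1).* Take a witness that $y^*$ is $\theta$-optimal for $H$. A plain arc that carries flow, or is used in condition 2, has $s\le\theta$. If such an arc is dropped, it has a bypass. By (5), all arcs of that bypass have $|s|\le17m\beta$.

Move the flow of each such arc to its bypass. Flow increases only on uncapacitated arcs, so the result is feasible in $H'$, and residual darts of kept arcs stay residual. Every new residual dart has slack at least $-17m\beta$.

In condition 2, replace a dropped forward dart by its bypass. Replace a dropped reverse dart by the reversed bypass, which now carries flow. Hence $\mathrm{err}_{H'}(y^*)\le17m\beta$.

*Proof of (F2).* Let $e$ be a level-$i$ out-anchor of $u$ of least slack in $H$, where $i<j$, and suppose it is dropped.

- If $e$ is not near, line 2 keeps an anchor of slack at most $s(e)+2\|y-y^*\|\le2s(e)$.
- If $e$ is near, then $p(u)$ is kept. It is a level-$i$ anchor because $R_j\subseteq R_i$, and its slack is at most $s(e)+16m\beta$ by (5).

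Thus $a_i^+(H',u)\le2^{L-j+1}a_i^+(G,u)+18m\beta$. In-anchors are symmetric. ∎

## Appendix C: Correctness of Algorithm 3

*Proof of Lemma 6.* We argue by induction on the phases, assuming that the arcs added to $B$ so far are tight. Their reverse arcs are then tight too.

*Number of terminals.* After a phase, $|b(T)/\mu-\partial x(T)|\le\zeta|T|$, and every arc between trees carries at most $2m^2$ units. So $|b(T)|/\mu\le3m^3$.

Call $T$ *active* if $|b(T)|/\mu\ge\zeta$. Each phase has an active tree, and $\mu$ at least halves in each phase. So a tree is active in $O(\log m)$ phases before it merges.

The support of $d$ lies in the active trees, the newly formed trees, and $r$. Hence the supports have total size $O(m\log m)$. They can be listed using a heap keyed by $|b(T)|$. Each rounding takes $O(\log m)$ comparisons.

*The assumption of Inject.* Suppose that line 3 changes $\mu$ to $\mu'$, and let $\alpha=1/\mu'-1/\mu$. Then $\alpha|b(T)|\le6m^3$ and $|d(T)-\alpha b(T)|\le2\zeta|T|$.

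Take an optimal flow, multiply it by $\alpha$, contract the trees, and discard flow cycles. Its paths carry at most $6m^4$ units in total. Since $B$ can be traversed in both directions, each path lifts to a simple tight path between representatives. This flow contributes at most $6m^5\cdot m^{-6}\le1/2$ to $\sigma\cdot z$.

The remaining demand is at most $2\zeta m$ in total. Route it on the arcs at $r$, which have $\sigma\le3C$. This contributes at most $1/2$. So the required flow $z$ exists.

*Tightness.* Initially $\Phi=O(m\log m)$. A call to Inject raises it by at most $k$, and a merge raises it by at most $2m^{-6}$. So $\Phi=O(m\log m)$ between calls, and $\sigma\cdot x=O(m\log m)$ by (1).

An arc with $\hat x_e\ge m^2$ therefore has $\sigma_e<1$. Its reduced cost is a nonnegative integer, so it is tight. The algorithm does not depend on the potential fixed in Section 5.2, so the arc is tight under every integral optimal potential. Every optimal potential is a convex combination of these.

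*Running time.* By (1), $\Phi\ge-O(m\log m)$. So the positive decreases $D$ sum to $O(m\log m)$, and all calls to Inject together take $m^{1+o(1)}$ time. ∎

## Appendix D: Correctness of Algorithm 4

We analyze one call to Inject, starting from the flow $x_0$. At first we assume that the tools of Section 5.1 keep their approximation guarantees however large $x$ becomes. We show at the end that $x$ stays polynomially bounded.

The call terminates. Center terminates by (1). In each call to Push, the lower bound on $x$ bounds $U$ from above, so there are finitely many steps.

**Notation.** The steps form a forest, in which the children of a step are the steps of its recursive call. Write $v\succ w$ if $v$ is a proper ancestor of $w$. For a step $v$, let

- $x_v$ be the centered flow after its line 1, and $p_v$ its push;
- $t_v$ be its fraction, and $d_v=t_vd'$ its demand;
- $\lambda_v=\lambda_\ell$, where $\ell$ is its depth.

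For $v\succeq w$, let $\varphi(w,v)$ be the product of the fractions on the path from $w$ up to, but excluding, $v$. Let $\varphi(w)$ be the product along the whole path to the top, times the fraction of $d$ given to the top-level call.

Each of $\varphi(\cdot,v)$ and $\varphi(\cdot)$ sums to 1 over the relevant leaves, and to at most 1 over the steps of any one depth. By induction on the depth,
$$d_w=\varphi(w)\,d-\sum_{v\succ w}\varphi(w,v)\,\partial p_v.\tag{6}$$
A leaf $a$ has $d_a=\partial p_a$. So the flow $\rho_a=\sum_{v\succeq a}\varphi(a,v)p_v$ routes $\varphi(a)d$.

At any moment, let $\tau$ be the sum of $\varphi(a)$ over the completed leaves. For each step $v$ whose push has been made, let $\omega_v=1-\sum_a\varphi(a,v)$, summed over its completed leaves. Only steps on the recursion stack have $\omega_v\ne0$.

Put $\nu=\sum_v\omega_vp_v$. The flow $x-\nu$ changes only by moves of Center, and by $\rho_a$ when a leaf $a$ is completed. Hence
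$$\partial(x-\nu)=\partial x_0+\tau d.\tag{7}$$

Let $Q_v=\max_{w\preceq v}\|x_v-x_w\|_{x_w}$. By (3), for $w\preceq v$,
$$|(g(x_v)-g(x_w))\cdot p_v|\le\eta Q_v,\qquad\|p_v\|_{x_w}\le\lambda_v+\eta Q_v.\tag{8}$$

Finally, let $M_0$ be the total charge of the moves of Center, and define
$$\Lambda=\sum_v\lambda_v,\qquad Q=\sum_vQ_v,\qquad M=M_0+\Lambda,$$
$$J=k+\max\{D,0\},\qquad I=1+2\kappa\Lambda+2\eta Q,\qquad E=J+I+\kappa M.$$

**Lemma 8.** *The increases of $\tilde\Phi=\Phi(x)-\sum_v\omega_v\,g(x_v)\cdot p_v$ total at most $I$. Consequently $\kappa M_0/(16\gamma)\le D+I$, and $-I\le\Phi(x_0)-\tilde\Phi\le D+I$ at all times.*

*Proof.* For a leaf $a$, the flow $\rho_a-\varphi(a)z$ is a circulation, and $g(x_a)\cdot z\le1-\|z\|_{x_a}$. Since $x_a$ is centered,
$$g(x_a)\cdot\rho_a\le\varphi(a)+\kappa\|\rho_a\|_{x_a}.\tag{9}$$
Completing $a$ raises $\tilde\Phi$ by $\sum_{v\succeq a}\varphi(a,v)\,g(x_v)\cdot p_v$. By (8) and (9), these increases total at most $1+\kappa(\Lambda+\eta Q)+\eta Q$.

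By (2) and (3), the push of $v$ raises $\tilde\Phi$ by at most $\eta\lambda_v$. A move of Center lowers $\tilde\Phi$ exactly as it lowers $\Phi$. Finally, $\tilde\Phi=\Phi$ at the start and at the end. ∎

The next two lemmas use one comparison. Put $\Psi=\sigma\cdot(x-\nu)$. Consider the moment at which $x=x_w$, and an earlier moment whose values we mark with primes. Let $M'$ be the part of $M$ incurred in between, and let $S=\sum_e(x'_e/x_e-1)$.

The increases of the numbers $\ln x_e$ in between total at most $M'$. So
$$\|x'-x\|_x\le S+2M'.$$
By (7), the flow $x'-x+(\nu-\nu')+(\tau-\tau')z$ is a circulation. Its product with $g(x)$ is at most
$$\Psi'-\Psi+(\tau-\tau')-S+\|\nu-\nu'\|_x-(\tau-\tau')\|z\|_x.$$
Since $x$ is centered, we obtain
$$(1-\kappa)\big(S+(\tau-\tau')\|z\|_x\big)\le\Psi'-\Psi+(\tau-\tau')+2\|\nu-\nu'\|_x+2\kappa M'.\tag{10}$$

**Lemma 9.** $Q=O(h(J+M))$.

*Proof.* We first bound the variation of $\Psi$. A move $\Delta$ of Center has $g(x)\cdot\Delta\le0$, so it raises $\Psi$ by at most $\|\Delta\|_x$. By (9), completing a leaf $a$ raises $\Psi$ by at most $\varphi(a)+2\|\rho_a\|_{x_a}$. So the increases of $\Psi$ total $O(1+M+\eta Q)$.

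The net decrease of $\Psi$ is $D$ plus the net decrease of $\sum_e\ln x_e$, and so it is at most $D+2M$. Hence the decreases of $\Psi$ total $O(J+M+\eta Q)$.

Fix a depth. For each step $v$ of that depth, apply (10) with $x'=x_v$ and with the descendant $w$ that attains $Q_v$. The time intervals involved are disjoint.

In $\nu-\nu'$, a push from the subtree of $v$ has coefficient at most 1. The push of a step $v'\succ v$ has coefficient at most $\varphi(v,v')$ in magnitude. By (8), the terms $\|\nu-\nu'\|_x$ therefore sum to at most $\Lambda+\eta Q$.

Since $Q_v\le S+2M'$, the values $Q_v$ at this depth sum to $O(J+M+\eta Q)$. Now sum over the $h$ depths, and use $h\eta=o(1)$. ∎

**Lemma 10.** *$\Lambda\le\Gamma E$, where $\Gamma=\gamma^{O(h)}$ and the constant does not depend on $c_1$.*

*Proof.* Apply (10) with $x'=x_0$, $\nu'=0$ and $\tau'=0$. We have $S\ge\sum_e\ln(x_{0,e}/x_e)$, and this sum is at most $2M$. So
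$$(1-\kappa)\,\tau\|z\|_x\le\Phi(x_0)-\Phi(x)+\sigma\cdot\nu+1+2\|\nu\|_x+4\kappa M.$$
The values $\lambda_v$ on the stack sum to at most $k$. So $\Phi(x)-\sigma\cdot\nu$ is within $k$ of $\tilde\Phi$, and $\|\nu\|_x\le k+\eta Q$. By Lemma 8, $\tau\|z\|_{x_w}=O(E)$ at every step $w$.

During the first top-level call, $t_0\|z\|_x\le1$, because $\|z\|_1\le m^6$ and $x\ge1/(60Cm)$. During each later top-level call, $\tau$ is at least the fraction of $d$ given to that call. Therefore, at every depth,
$$\sum_w\varphi(w)\|z\|_{x_w}=O(E\log m).$$

Suppose that $w$ is not the last step of its call. Then $t_wU>\lambda_w/4$, so $\lambda_w\le4\gamma\|f\|_{x_w}$ for every flow $f$ that routes $d_w$. By (6) and (8),
$$\lambda_w\le4\gamma\Big(\varphi(w)\|z\|_{x_w}+\sum_{v\succ w}\varphi(w,v)(\lambda_v+\eta Q_v)\Big).$$
The last step of a recursive call has a smaller $\lambda$ than its parent. The last steps of the top-level calls contribute $O(k\log m)$ in total.

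So the sum $\Lambda_\ell$ of $\lambda_w$ over depth $\ell$ satisfies
$$\Lambda_\ell=O(\gamma)\Big(E\log m+\sum_{i<\ell}\Lambda_i\Big).$$
The lemma follows by induction on $\ell$. ∎

**Corollary 11.** *Inject meets its specification.*

*Proof.* Choose $c_1$ so that $\kappa\le1/(1000\gamma\Gamma)$. By Lemmas 8 and 10,
$$\kappa M\le16\gamma(J+I)+\kappa\Gamma E,$$
and so $E\le18\gamma(J+I)$. By Lemma 9 and $\eta=\kappa^3$, we have $\eta Q\le\kappa E$. Hence
$$I\le1+4\kappa\Gamma E\le1+(J+I)/10.$$
Since $J\ge2$, this gives $I\le J$. If $D<0$, then $J=k$, and Lemma 8 gives $D\ge-I\ge-k$.

Also $M\le E/\kappa=J\,m^{o(1)}$. There are at most $M/\eta$ moves of Center and $O(\gamma M/\eta)$ reports. The routing in a step $v$ of depth $\ell$ takes time $O(\gamma k_\ell)=O(\gamma K\lambda_v/\eta)$. The total time is therefore $J\,m^{o(1)}$.

It remains to bound $x$ from above. In Algorithm 3 we have $\Phi(x_0)=O(m\log m)$, so $I\le J=O(m\log m)$ by (1). Let $Y$ be the largest value of $\sigma\cdot x$ during the call. By (3) and Lemma 8, at all times
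$$\Phi(x)\le\tilde\Phi+k+h\eta Y\le O(m\log m)+h\eta Y.$$
With (1), this gives $Y=O(m\log m)$, and so $x_e=O(m^7\log m)$ for every arc. The lengths therefore stay in the range assumed in Section 5.1. ∎
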